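\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remar}[equation]{Remark}
\newtheorem{defin}[equation]{Definition}
\newenvironment{remark}{\begin{remar}\rm}{\end{remar}}
\newenvironment{definition}{\begin{defin}\rm}{\end{defin}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\square$\medskip}

\begin{document}
\title{Non-isotopic symplectic forms on the four-torus from equivariant configuration space integrals}
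\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the space of symplectic forms on $T^4$ in any cohomology class of non-zero square has infinitely many connected components. This disproves the torus case of the uniqueness conjecture for hyperk\"ahler surfaces. The same conclusion holds for the class of the Thurston form on $S^1\times Y$, for every surface bundle $Y$ over the circle with fiber of positive genus. The components are distinguished by the integral of a product of three equivariant propagators, which we compute by Lescop's method for null Lagrangian-preserving surgeries. Our manifolds contain no holomorphic spheres. We use spheres in a compactified infinite cyclic covering instead.
\end{abstract}

\tableofcontents

\section{Introduction}

In this article, two symplectic forms on a closed manifold $X$ are \emph{isotopic} if a path of cohomologous symplectic forms joins them. For $a\in H^2(X;\RR)$, the space of symplectic forms in the class $a$ is denoted by $\CS_a(X)$. Its connected components are the isotopy classes.

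McDuff found disconnected spaces $\CS_a(X)$ in dimension six \cite{mcduffex}. In dimension four, the first examples that I know of are due to Lin and Wu \cite{linwu}. They are irrational ruled surfaces, so they are swept out by holomorphic spheres. For hyperk\"ahler surfaces, that is for $T^4$ and for the K3 surface, $\CS_a(X)$ has been conjectured to be connected. See \cite{salamon} and the problem list in \cite[Chapter 14]{ms}. Donaldson proposed a geometric flow on $\CS_a(X)$ as an approach to this uniqueness problem \cite{donaldson,ks}. We show that the conjecture fails for $T^4$, in every class. To my knowledge, no disconnected $\CS_a(X)$ was known for an aspherical $4$-manifold $X$.

Our invariant comes from knot theory. Following Kuperberg and Thurston \cite{kt} and March\'e \cite{marche}, Lescop defined knot invariants by intersecting \emph{equivariant propagators} in infinite cyclic coverings of configuration spaces. In \cite{lescop}, she computed their variation under Lagrangian-preserving replacements of handlebodies that lift to the covering. Her method is to write the propagator, on the product of a handlebody by its exterior, as a finite sum of products. The variation is then expressed by triple intersections.

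Watanabe carried these invariants over to families of $4$-manifolds \cite{watanabe}. He and, by another method, Budney and Gabai \cite{bg} proved that the mapping class group of $S^1\times D^3$ is not finitely generated. The diffeomorphisms used below are versions of theirs. We apply Lescop's method to show that they remain distinct in $S^1\times Y$ for every closed $3$-manifold $Y$. We then prove that, when $Y$ fibers, the pulled-back symplectic forms remember their isotopy classes.

\subsection{Conventions and notation}

Manifolds are smooth and oriented, and $S^1=\RR/\ZZ$ has the coordinate $\theta$. In Sections~\ref{secdef} to~\ref{secsurg}, forms and cohomology have complex coefficients. A form on a closed subset is a form defined near this subset, and equalities on closed subsets are meant to hold near them. The symbol $\times$ also denotes the exterior product of forms pulled back from the two factors of a product.

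Throughout, $Y$ is a closed connected $3$-manifold, $\BB$ is the interior of a closed $3$-ball in $Y$, and
$$X=S^1\times Y.$$
A diffeomorphism of $X$ is \emph{tubular} if it has compact support in $S^1\times\BB$. Every closed $2$-form is exact on $S^1\times \BB$, so tubular diffeomorphisms act trivially on $H^2(X;\RR)$.

Let $\Sigma$ be a closed connected surface of genus at least one with an area form $\sigma$, and let $\phi$ be a diffeomorphism of $\Sigma$ that preserves $\sigma$. Set
$$Z=S^1\times\Sigma,\qquad W=\RR\times Z,\qquad \tau(r,\theta,y)=(r+1,\theta,\phi(y)).$$
Then $W/\tau=S^1\times Y$, where $Y$ is a mapping torus of $\phi$. For $c>0$, the form
$$\omega=c\,dr\wedge d\theta+\sigma$$
descends to a symplectic form on $X=W/\tau$, as in \cite{thurston}. We call such a pair $(X,\omega)$ \emph{fibered}. Every oriented surface bundle over the circle with connected fiber of positive genus arises as such a $Y$.

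\subsection{Statement of the main theorem}

\begin{theorem}\label{thmmain}
Let $(X,\omega)$ be either $T^4$ with any constant symplectic form, or a fibered pair. There are tubular diffeomorphisms $f_m$ of $X$, for $m\geq3$, with the following properties.
\begin{enumerate}
\item The forms $f_m^*\omega$ are cohomologous to $\omega$, and they are homotopic to $\omega$ among non-degenerate $2$-forms.
\item They are pairwise non-isotopic.
\item If $b_1(Y)=1$, no two of them are joined by a path of symplectic forms, even with a varying cohomology class.
\end{enumerate}
In particular, $\CS_a(T^4)$ has infinitely many connected components for every $a\in H^2(T^4;\RR)$ such that $a^2\neq0$.
\end{theorem}

The theorem results from two independent statements. Let $\Lambda$ be the set of triples $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of complex numbers different from $1$ whose product is $1$. For $\lambda\in\Lambda$, set $\lambda^{-1}=(\lambda_1^{-1},\lambda_2^{-1},\lambda_3^{-1})$ and
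$$V_m(\lambda)=\det\begin{pmatrix}1&1&1\\ \lambda_1&\lambda_2&\lambda_3\\ \lambda_1^m&\lambda_2^m&\lambda_3^m\end{pmatrix}.$$
The first statement is a surgery formula for the isotopy invariant $\Theta_\lambda$ of Section~\ref{secdef}.

\begin{theorem}\label{thmsurg}
For any $Y$, the tubular diffeomorphisms $f_m$ of Subsection~\ref{subfm} satisfy
$$\Theta_\lambda(f_m)=\pm q\left(V_m(\lambda)+V_m(\lambda^{-1})\right)$$
for all $\lambda\in\Lambda$, where $q$ is a non-zero integer and the sign does not depend on $\lambda$. The $f_m$, for $m\geq3$, are pairwise non-isotopic.
\end{theorem}

The right-hand side is the evaluation of a theta graph whose edges are beaded by $1$, $t$ and $t^m$. Watanabe obtained formulae of this kind for $S^1\times D^3$ and for products of $S^1$ with homology spheres \cite{watanabe}. We need fibered manifolds $Y$, so we give a complete proof. The second statement is the new symplectic ingredient.

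\begin{theorem}\label{thmrig}
Let $(X,\omega)$ be a fibered pair, and let $f$ be a tubular diffeomorphism. If $f^*\omega$ is isotopic to $\omega$, then $f$ is smoothly isotopic to the identity of $X$. When $b_1(Y)=1$, it suffices that some path of symplectic forms joins $f^*\omega$ to $\omega$.
\end{theorem}

\begin{remark}
Donaldson's flow stays in a component of $\CS_a(T^4)$. Theorem~\ref{thmmain} therefore shows that it cannot converge smoothly to the constant form for all initial data. The theorem says nothing about the K3 surface. It also leaves open whether every symplectic form on $T^4$ is diffeomorphic to a constant one, and whether our forms on $T^4$ are joined by paths with a varying class.
\end{remark}

\subsection{Organization of the article}

Section~\ref{secdef} defines $\Theta_\lambda$. In Section~\ref{secprel}, we construct the $f_m$ and we normalize the propagators near their supports. Theorem~\ref{thmsurg} is proved in Section~\ref{secsurg}. Section~\ref{secrig} contains the proof of Theorem~\ref{thmrig} and can be read on its own. Theorem~\ref{thmmain} is deduced in Section~\ref{secmain}. Besides standard differential topology, we use two external results, which are stated as Theorems~\ref{thmruled} and~\ref{thmee}.

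\section{Definition of the invariant $\Theta_\lambda$}\label{secdef}

\subsection{Configuration spaces and their coverings}

Let $f$ be a diffeomorphism of $X$ that preserves the orientation and the class $[d\theta]$. Its mapping torus is
$$E=X\times[0,1]/\bigl((p,1)\sim(f(p),0)\bigr).$$
Let $E^{[2]}$ be the closed $9$-manifold of pairs of points in a same fiber of $E\to S^1$. Its diagonal $\Delta$ is connected and has codimension $4$.

As in \cite{lescop}, we use the infinite cyclic covering of $E^{[2]}$ whose points are classes of paths in a fiber. Two paths are equivalent if they have the same ends and if $[d\theta]$ vanishes on the loop that they form. For $t\in\CC^*$, a \emph{$t$-form} on a subset of $E^{[2]}$ is a form on its preimage that is multiplied by $t$ under the generator of the covering group. The product of a $t$-form and a $t'$-form is a $tt'$-form. When $t=1$, a $t$-form is an ordinary form.

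Short paths define a \emph{preferred lift} of a neighborhood of $\Delta$. Near $\Delta$, we regard $t$-forms as ordinary forms by reading them on this lift.

The same definitions apply to a single fiber $X^2$. We also use $t$-forms on $X$, with respect to the covering $\RR\times Y$. When $t\neq1$, the complex of $t$-forms on $S^1$ is acyclic. By the K\"unneth formula and the Wang sequence, so are the complexes of $t$-forms on $X$, $X^2$ and $E^{[2]}$.

\subsection{Equivariant propagators}

\begin{definition}
Let $t\neq1$. A \emph{$t$-propagator} of $E$ is a closed $t$-form of degree $3$ on $E^{[2]}\setminus\Delta$ whose integral over a small linking $3$-sphere of $\Delta$ is $1$. A $t$-propagator of $X$ is defined in the same way on $X^2\setminus\Delta$.

For $\lambda\in\Lambda$, a triple $(P_1,P_2,P_3)$ is \emph{admissible} if each $P_j$ is a $\lambda_j$-propagator and if $P_1=P_2=P_3$ near $\Delta$.
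\end{definition}

By acyclicity and the Thom isomorphism, integration over the linking sphere identifies the degree $3$ cohomology of $t$-forms on $E^{[2]}\setminus\Delta$ with $\CC$. Thus $t$-propagators exist, and they are unique up to exact $t$-forms. The same is true for $X$.

The square of a form of degree $3$ is zero. For an admissible triple, the products $P_j\wedge P_k$ therefore have compact support in $E^{[2]}\setminus\Delta$. This is why we need neither a compactification nor a parallelization.

\begin{proposition}\label{propdef}
Assume that $E$ has an admissible triple. Then
$$\Theta_\lambda(f)=\int_{E^{[2]}\setminus\Delta}P_1\wedge P_2\wedge P_3$$
depends only on $\lambda$ and on the isotopy class of $f$.
\end{proposition}
\bp
The integrand is an ordinary form because $\lambda_1\lambda_2\lambda_3=1$. Any other admissible triple reads $(P_j+d\eta_j)_j$, and the triples $(P^s_j=P_j+s\,d\eta_j)_j$ are admissible for $s\in[0,1]$. The derivative of $P_1^s\wedge P_2^s\wedge P_3^s$ with respect to $s$ is
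$$d\left(\eta_1\wedge P^s_2\wedge P^s_3+\eta_2\wedge P^s_3\wedge P^s_1+\eta_3\wedge P^s_1\wedge P^s_2\right).$$
The form in parentheses has compact support, so the integral is constant. Finally, an isotopy induces an isomorphism of mapping tori that respects all the structures above.
\eop

\begin{lemma}\label{lemdiag}
Let $U$ be a thin tubular neighborhood of $\Delta$ in $X^2$. If $P$ is a $t$-propagator of $X$ and $P'$ is a $t'$-propagator of $X$, then $P-P'$ is exact on $U\setminus\Delta$.
\end{lemma}
\bp
By uniqueness, it suffices to treat one choice of propagators. Let $u_{S^1}$ and $u_Y$ be Thom forms of the diagonals of $(S^1)^2$ and $Y^2$ such that $u=u_{S^1}\wedge u_Y$ is supported inside $U$. There is a form $\eta$ on $X^2\setminus\Delta$ that vanishes outside $U$ and satisfies $d\eta=u$. Regard $u_{S^1}$ and $\eta$ as $t$-forms by means of the preferred lifts. By acyclicity, $u_{S^1}=dg_t$ for a $t$-form $g_t$ of degree $0$ on $(S^1)^2$. By the Stokes theorem, $g_tu_Y-\eta$ is a $t$-propagator.

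On $U$, the function $g_t-g_{t'}$ is constant. The form $u_Y$ is exact on $U$, since its restriction to $\Delta$ represents the pull-back of the Euler class of $Y$, which is zero.
\eop

\section{Preliminaries for the proof of Theorem~\ref{thmsurg}}\label{secprel}

\subsection{A Lagrangian-preserving diffeomorphism}\label{subbeta}

Consider the boundary connected sums
$$H=(S^2\times D^2)\,\natural\,(S^2\times D^2)\qquad\mbox{and}\qquad A=H\,\natural\,(S^1\times D^3).$$
Let $S_1$ and $S_2$ be the core spheres and let $S_3$ be the core circle. Let $D_1$, $D_2$ and $D_3$ be disjoint dual disks, of dimensions $2$, $2$ and $3$. Let $\alpha_1$, $\alpha_2$ and $\alpha_3$ be Thom forms of these disks, with disjoint supports, such that $\int_{S_i}\alpha_i=1$. Their degrees are $2$, $2$ and $1$. Together with $\alpha_0=1$, they form a basis of $H^*(A)$.

A diffeomorphism $g$ of a manifold $M$ that is the identity near $\partial M$ has a \emph{variation}
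$$\var_g\colon H_2(M,\partial M)\to H_2(M),\qquad [z]\mapsto[g(z)-z].$$
When $M$ is $H$, $A$, or the universal covering $\tilde A$ of $A$, the map $H_2(M)\to H_2(M,\partial M)$ is zero. In these cases, the variation is additive under composition.

We recall the \emph{barbell diffeomorphism} of Budney and Gabai \cite{bg}. View $H$ as the exterior of two parallel proper arcs $a_1$ and $a_2$ in $D^4$. Then $S_i$ is a linking sphere of $a_i$, and $D_i$ is a half-disk between $a_i$ and $\partial D^4$. Swing a piece of $a_1$ around $S_2$ and back to its place. Extend this loop of arcs to an ambient isotopy that is fixed near $a_2\cup\partial D^4$. Since $\pi_1(SO(3))=\ZZ/2\ZZ$, after running the loop twice we may assume that the final map is also the identity near $a_1$. It restricts to a diffeomorphism $b$ of $H$ that is the identity near $\partial H$. The track of $D_1$ is a homology in $D^4\setminus a_2$ between $b(D_1)-D_1$ and the track of $a_1$, up to sign. Hence
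\begin{equation}\label{eqvar}
\var_b(D_1)=pS_1+qS_2\qquad\mbox{with } q\neq0.
\end{equation}

The manifold $H$ has a unique positive parallelization up to homotopy, because $\pi_2(SO(4))=0$. So the derivative of $b$ defines an element $[db]$ of the group $[(H,\partial H),(GL_4^+(\RR),1)]$. This group is finite, because $(H,\partial H)$ has handles of indices $2$ and $4$ only and $\pi_4(SO(4))$ is finite. The class $[d(b^{n+1})]$ is the image of $[d(b^n)]$ under the bijection $x\mapsto(x\circ b)[db]$. Thus $[d(b^n)]$ is trivial for some $n\geq1$. We replace $b$ by this power. Now (\ref{eqvar}) still holds, and \emph{$db$ is null-homotopic relative to the boundary}.

Choose two orientation-preserving embeddings of $H$ into the interior of $A$. The first one is standard. The second one agrees with the first one on the two summands $S^2\times D^2$, but the $1$-handle that joins them runs once along $S_3$. They transport $b$ to two diffeomorphisms $b'$ and $b''$ of $A$. Set
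$$\beta=b''\circ(b')^{-1}.$$
The two embeddings induce the same map on $H_2$. By duality, $b'$ and $b''$ have the same variation, so $\var_\beta=0$. This is our Lagrangian-preserving condition. Since $H_1(A,\partial A)=0$ as well, there are forms $\gamma_i$ with compact support in the interior of $A$ such that
$$\beta^*\alpha_i=\alpha_i+d\gamma_i.$$
Let $\rho\colon[0,1]\to[0,1]$ be a smooth function that is $0$ near $0$ and $1$ near $1$. The closed forms
$$\hat\alpha_0=1,\qquad \hat\alpha_i=\alpha_i+d(\rho\gamma_i)\quad(i=1,2,3)$$
on $A\times[0,1]$ descend to the mapping torus $E(A)$ of $\beta$.

\begin{lemma}\label{lemtripod}
$\displaystyle\int_{E(A)}\hat\alpha_1\wedge\hat\alpha_2\wedge\hat\alpha_3=\pm q.$
\end{lemma}
\bp
Since $\alpha_3\wedge\alpha_2=0$, the closed form $\kappa=\hat\alpha_3\wedge\hat\alpha_2$ vanishes near the whole boundary of $A\times[0,1]$. We may therefore replace $\hat\alpha_1$ by $\alpha_1$, and the integral is $\pm\int_{D_1\times[0,1]}\kappa$.

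Let $\tilde\beta$ be the lift of $\beta$ to $\tilde A$ that is the identity near the boundary, and let $\tilde D_1$ be a lift of $D_1$. Let $h$ be a primitive of $\alpha_3$ on $\tilde A$. Then $\kappa$ lifts to $d\left((h+\rho\gamma_3)\hat\alpha_2\right)$, and $h+\gamma_3=h\circ\tilde\beta$. The form $\hat\alpha_2$ vanishes on $D_1\times\{0\}$ and on $\partial D_1\times[0,1]$. The form $h\alpha_2$ is closed and it vanishes on $\tilde D_1$. By the Stokes theorem,
$$\int_{D_1\times[0,1]}\kappa=\pm\int_{\tilde\beta(\tilde D_1)}h\alpha_2=\pm\int_{\var_{\tilde\beta}(\tilde D_1)}h\alpha_2.$$
The disk $\tilde D_1$ meets one lift $\tilde S_1$ of $S_1$ and no lift of $S_2$. The two lifted copies of $H$ that contain $\tilde S_1$ contain consecutive lifts $\tilde S_2'$ and $\tilde S_2''$ of $S_2$. So (\ref{eqvar}) gives $\var_{\tilde\beta}(\tilde D_1)=q(\tilde S''_2-\tilde S'_2)$. The covering transformation that maps $\tilde S_2'$ to $\tilde S_2''$ adds $\pm1$ to $h$, and the last integral is $\pm q$.
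\eop

\subsection{The diffeomorphisms $f_m$}\label{subfm}

We embed $A$ in $X$ so that its cores form a Borromean link. Let $B$ be a small $4$-ball in $S^1\times\BB$. Let $F_1$ and $F_2$ be disjoint $3$-balls in $B$, with boundaries $S_1$ and $S_2$. Thicken a wedge of a meridian of $S_1$ and a meridian of $S_2$ to a once-punctured torus $F_3$ embedded in $B\setminus(S_1\cup S_2)$, and set $S_3=\partial F_3$.

Join a base point outside $B$ to each $S_i$ by an arc in $S^1\times\BB$. Choose the arcs disjoint apart from the base point, and so that they meet $F_1\cup F_2\cup F_3$ only at their ends, the end on $S_i$ lying on $F_i$ only. Let $K$ be the union of the $S_i$ and of the arcs. The class $[d\theta]$ vanishes on $K$, and we fix a \emph{preferred lift} of $K$ in $\RR\times Y$. The arcs may wind around the factor $S^1$ as many times as we wish.

For each $i$, there is a closed form $\zeta_i$ on $X\setminus S_i$, dual to $F_i$, that vanishes outside $B$ and near $K\setminus S_i$. For $i=3$, take a Thom form of $F_3$. For $i=1,2$, start with a Thom form of $F_i$. It is exact near $S_3$, because $S_3$ bounds $F_3$ in the complement of $S_i$. Choose the primitive that vanishes near the end of the arc on $S_3$, cut it off, and subtract its differential. The degrees of $\zeta_1$, $\zeta_2$ and $\zeta_3$ are $1$, $1$ and $2$. On $F_3$, the forms $\zeta_1$ and $\zeta_2$ vanish near the boundary and have periods $(\pm1,0)$ and $(0,\pm1)$. Therefore
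\begin{equation}\label{eqborro}
\int\zeta_1\wedge\zeta_2\wedge\zeta_3=\pm\int_{F_3}\zeta_1\wedge\zeta_2=\pm1.
\end{equation}

Let $\zeta_i^t$ be the $t$-form that equals $\zeta_i$ on the lift of $B$ containing the preferred lift of $S_i$. Given $m$, we choose the windings of the arcs so that, on one fixed lift of $B$,
\begin{equation}\label{eqbeads}
\zeta_1^t=\zeta_1,\qquad\zeta_2^t=t\,\zeta_2,\qquad\zeta_3^t=t^m\zeta_3.
\end{equation}

Identify a thin regular neighborhood of $K$ with $A$, respecting the orientation and the cores. \emph{Define $f_m$ to be $\beta$ on $A$ and the identity elsewhere.}

Fix a thin outer collar $[0,3]\times\partial A$. For $s\in[0,3]$, set
$$A_s=A\cup([0,s]\times\partial A),\qquad O_s=X\setminus\mathring A_s,\qquad C=A_3\cap O_2.$$
Extend the $D_i$ and the $\alpha_i$ through the collar as products. We read $t$-forms over $A_3$ on its preferred lift. When $A_3$ is thin enough, we have the following property.
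\begin{equation}\label{eqcollar}
\mbox{On $C$, the $\zeta_i^t$ do not depend on $t$, and they have disjoint supports.}
\end{equation}

\subsection{Normalizing the propagators}

Choose a metric on $X$ that is a product near the collar. Let $U$ be the set of pairs at distance at most $\varepsilon$, where $\varepsilon$ is so small that $U$ is a tubular neighborhood of $\Delta$ disjoint from $A_1\times O_2$. Set
$$N=U\cup(A_3\times A_3).$$
Short paths and paths in $A_3$ define a preferred lift of $N$, on which we read $t$-forms. Over $A_1\times O_2$, the preferred lift of $A_1$ identifies our covering with the pull-back of the covering of $O_2$.

Let $\iota$ exchange the two points of a pair. It preserves the orientations of $X^2$, of $E^{[2]}$ and of the linking spheres of $\Delta$. It pulls back a $t^{-1}$-propagator to a $t$-propagator.

The following proposition is the analogue of the normalization in \cite[Section 3.1]{lescop}.

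\begin{proposition}\label{propnorm}
For $\lambda\in\Lambda$, there are $\lambda_j$-propagators $P_j$ of $X$ with the following properties, after possible changes of sign of the $\zeta_i$ that do not depend on $\lambda$.
\begin{enumerate}
\item $P_1=P_2=P_3$ on $N\setminus\Delta$.
\item On $A_1\times O_2$, we have $P_j=\sum_{i=0}^3\alpha_i\times\xi_{ij}$ for closed $\lambda_j$-forms $\xi_{ij}$ on $O_2$. For $i\geq1$, the difference $\xi_{ij}-\zeta_i^{\lambda_j}$ is exact on $O_2$ and vanishes on $C$.
\item The forms $\iota^*P_j$ have the second property with $\lambda^{-1}$ instead of $\lambda$.
\end{enumerate}
\end{proposition}
\bp
Let $P^t$ be any $t$-propagator of $X$. We first compute its class on $A_1\times O_2$. By the K\"unneth formula, this class reads $\sum_i[\alpha_i]\times x_i^t$.

Let $S_0$ be a point of $A$ and set $D_0=A_2$. Since $X$ is acyclic, the degree $k$ cohomology of $t$-forms on $O_2$ is isomorphic to $H^{k+1}(A_2,\partial A_2)$. The classes of $D_0,\dots,D_3$ form a basis of $H_*(A_2,\partial A_2)$, so $x_i^t$ is determined by its periods on the $\partial D_l\subset\partial A_2$ of the appropriate dimension. Such a period is $\int_{S_i\times\partial D_l}P^t$. By the Stokes theorem, it is the intersection number of $S_i\times D_l$ with $\Delta$, up to a sign that does not depend on $t$. It is therefore $\pm1$ if $l=i$ and $0$ otherwise.

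After fixing the signs of the $\zeta_i$, we get $x_i^t=[\zeta_i^t]$ for $i\geq1$. The restriction of $x_0^t$ to $H^3(C)=\CC$ does not depend on $t$, so we can represent $x_0^t$ by a form $\zeta_0^t$ whose restriction to $C$ does not depend on $t$. Thus $P^t$ is cohomologous on $A_1\times O_2$ to
$$\Pi^t=\sum_{i=0}^3\alpha_i\times\zeta_i^t,$$
and the restriction $\Pi$ of $\Pi^t$ to $A_1\times C$ does not depend on $t$. Similarly, $P^t$ is cohomologous to $\iota^*\Pi^{1/t}$ on $O_2\times A_1$.

Next, we show that $P^t-P^{t'}$ is exact on $N\setminus\Delta$. Its integral over a linking sphere is zero, so its class comes from a unique $x\in H^3(N)$. The intersection $U\cap A_3^2$ retracts onto the diagonal of $A_3$, and $H^2(A_3^2)$ maps onto its $H^2$. By the Mayer--Vietoris sequence, $H^3(N)$ injects into $H^3(U)\oplus H^3(A_3^2)$. The first component of $x$ vanishes by Lemma~\ref{lemdiag}, since $H^3(U)$ injects into $H^3(U\setminus\Delta)$. Since $H^*(A)$ injects into $H^*(\partial A)$, the space $H^3(A_3^2)$ injects into $H^3(A_1\times C)$, where both propagators have the class $[\Pi]$. So $x=0$.

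Add an exact form to the restriction of $P^{\lambda_1}$ to $N\setminus\Delta$, in order to get a form $Q$ that equals $\Pi$ on $A_1\times C$ and $\iota^*\Pi$ on $C\times A_1$. By the previous paragraph, each $P^{\lambda_j}$ can be changed by an exact form to a propagator $P_j$ that equals $Q$ on $N\setminus\Delta$. This gives the first property.

The form $P_j-\Pi^{\lambda_j}$ is exact on $A_1\times O_2$ and it vanishes on $A_1\times C$. By the K\"unneth formula for $A_1\times(O_2,C)$,
$$P_j-\Pi^{\lambda_j}=\sum_i\alpha_i\times\epsilon_{ij}+d\eta_j,$$
where the $\epsilon_{ij}$ are closed and vanish on $C$, and $\eta_j$ vanishes on $A_1\times C$. By the absolute K\"unneth formula, the $\epsilon_{ij}$ are exact on $O_2$. Since $N\cap(A_1\times O_2)=A_1\times C$, we can extend $\eta_j$ to a $\lambda_j$-form on $X^2$ that vanishes on $N$ and on $O_2\times A_1$. Subtracting $d\eta_j$ from $P_j$ gives the second property and keeps the first one. The same operation on $O_2\times A_1$ gives the third one.
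\eop

\section{Proof of Theorem~\ref{thmsurg}}\label{secsurg}

\subsection{An admissible triple for the mapping torus}

Let $E$ be the mapping torus of $f_m$, and let $E(A_s)\subset E$ be the mapping torus of its restriction to $A_s$. The manifold $E^{[2]}$ is the union of the four closed sets
$$R_1=O_0^2\times S^1,\qquad R_2=E(A_1)\times O_2,\qquad R_3=\iota(R_2),\qquad R_4=E(A_3)^{[2]}.$$
Take the $P_j$ of Proposition~\ref{propnorm}. Define $\hat P_j$ on $R_1\setminus\Delta$ as the pull-back of $P_j$. On $R_2$, set
$$\hat P_j=\sum_{i=0}^3\hat\alpha_i\times\xi_{ij}.$$
On $R_3$, similarly replace the $\alpha_i$ by the $\hat\alpha_i$ in the expression of $P_j$. Since $\hat\alpha_i=\alpha_i$ outside the interior of $A$, these closed forms agree on the overlaps. On the part of $R_4$ where they are defined so far, the three $\hat P_j$ are equal to a same ordinary form $\hat Q$.

\begin{lemma}\label{lemext}
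The form $\hat Q$ extends to a closed form on $R_4\setminus\Delta$.
\end{lemma}
\bp
Set $R'=R_4\cap(R_1\cup R_2\cup R_3)$. The obstruction lies in $H^4(R_4\setminus\Delta,R'\setminus\Delta)$. This pair fibers over $S^1$. Its fiber is $(M\setminus\Delta,M'\setminus\Delta)$, where
$$M=A_3^2,\qquad M'=M\setminus\CV,\qquad\CV=(\mathring A_0\times\mathring A_2)\cup(\mathring A_2\times\mathring A_0).$$
On the fiber over $0$, we have $\hat\alpha_i=\alpha_i$, and $P_1$ provides an extension. So the obstruction restricts to zero on this fiber. By the Wang sequence, it suffices to prove that $H^3(M\setminus\Delta,M'\setminus\Delta)=0$.

Near the diagonal, $M'$ coincides with $(A_3\setminus\mathring A_0)^2$. The Thom isomorphism gives an exact sequence
$$H^3(M,M')\to H^3(M\setminus\Delta,M'\setminus\Delta)\to H^0(A_3,A_3\setminus\mathring A_0)=0.$$
The first space is the compactly supported cohomology $H^3_c(\CV)$. By the Mayer--Vietoris sequence, $H^*_c(\CV)\cong H_c^*(\mathring A)\otimes H_c^*(\mathring A)$. Now $H^k_c(\mathring A)\cong H_{4-k}(A)$ vanishes for $k\leq1$, so $H^3_c(\CV)=0$.
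\eop

We use this one extension for the three $\hat P_j$. The resulting triple is admissible.

\subsection{Computing the integral}

The $9$-form $\hat P_1\wedge\hat P_2\wedge\hat P_3$ vanishes on $R_1$, where it is pulled back from an $8$-manifold. It vanishes on $R_4$, where its factors are equal. Only $R_2$ and $R_3$ contribute.

The integral over $R_2$ is a signed sum of terms
$$\int_{E(A)}\hat\alpha_i\wedge\hat\alpha_k\wedge\hat\alpha_l\;\int_{O_2}\xi_{i1}\wedge\xi_{k2}\wedge\xi_{l3}.$$
The first integrand must have degree $5$. So $(i,k,l)$ is a permutation of $(1,2,3)$, $(1,1,3)$ or $(2,2,3)$.

In the second integral, we may replace the factors by $\zeta_i^{\lambda_1}$, $\zeta_k^{\lambda_2}$ and $\zeta_l^{\lambda_3}$, one at a time. Indeed, each replacement changes a factor by an exact form, and the resulting boundary term contains the product of the two other factors on $\partial O_2\subset C$. This product vanishes by (\ref{eqcollar}), or because $\zeta_1\wedge\zeta_1=\zeta_2\wedge\zeta_2=0$. After the replacement, these last equalities also kill the terms with a repeated index.

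The forms $\hat\alpha_i\times\zeta_i$ have degree $3$, so they anticommute. By (\ref{eqbeads}), the six remaining terms add up to
$$V_m(\lambda)\int_{R_2}(\hat\alpha_1\times\zeta_1)\wedge(\hat\alpha_2\times\zeta_2)\wedge(\hat\alpha_3\times\zeta_3).$$
By Lemma~\ref{lemtripod} and (\ref{eqborro}), this is $\pm q\,V_m(\lambda)$. Since $\iota$ preserves the orientation, the third property of Proposition~\ref{propnorm} shows that $R_3$ contributes $\pm q\,V_m(\lambda^{-1})$, with the same sign. This proves the formula.

The set $\Lambda$ is dense in the torus $\{\lambda_1\lambda_2\lambda_3=1\}$. The characters of this torus are linearly independent, and they are indexed by the triples of exponents modulo $(1,1,1)$. Once sorted, the exponents of the six monomials of $V_m(\lambda)$ have successive gaps $(1,m-1)$. Those of $V_m(\lambda^{-1})$ have gaps $(m-1,1)$. For $m\geq3$, no cancellation occurs, and different values of $m$ involve different characters. By Proposition~\ref{propdef}, the $f_m$ are pairwise non-isotopic.
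\eop

\section{Proof of Theorem~\ref{thmrig}}\label{secrig}

\subsection{Sketch of the proof}

This section uses another infinite cyclic covering of $X$, namely $W=\RR\times Z$. Suppose that a path of symplectic forms joins $\omega$ to $f^*\omega$. By running through the path slowly as $r$ increases, we obtain a symplectic form on $W$ that is $\omega$ on the left and the lift of $f^*\omega$ on the right. Since $f$ is tubular, this lift equals $\omega$ near the integral levels. We can cut at such a level and get a form $\Omega$ that is standard at both ends.

Cutting one period later changes $\Omega$ by one copy of $f$. Up to homotopy, it also changes $\Omega$ by the translation $\tau$. Holomorphic spheres convert $\Omega$ into a diffeomorphism, and the copy of $f$ becomes the commutator of this diffeomorphism with $\tau$. Such a commutator is trivial in $X$.

Slow interpolation in a cyclic covering is a classical device in the study of diffeomorphisms of products with a circle, see \cite{blr}. The use of holomorphic spheres to construct diffeomorphisms is due to Gromov \cite{gromov}.

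\subsection{From symplectic forms to diffeomorphisms}

The coordinate $z=\exp(2\pi(r+i\theta))$ identifies $W$ with the complement of
$$\Sigma_0=\{0\}\times\Sigma\qquad\mbox{and}\qquad\Sigma_\infty=\{\infty\}\times\Sigma$$
in $\overline W=\CC P^1\times\Sigma$. Let $F$ be the homology class of $\CC P^1\times\{y\}$.

\begin{theorem}[\cite{gromov,mcduffruled,liliu,lm}]\label{thmruled}
Let $\Sigma$ have genus at least one. Let $J$ be an almost complex structure on $\overline W$ that is tamed by a symplectic form cohomologous to a sum of positive area forms of the two factors. Then every point lies on exactly one $J$-holomorphic sphere in the class $F$. These spheres are embedded, and they are the fibers of a smooth fibration. The fibration varies smoothly along any smooth path of such structures $J$.
\end{theorem}

Here, the classification of symplectic forms on ruled surfaces \cite{liliu,lm} provides one symplectic sphere in the class $F$. No genericity is needed, because $F$ generates the spherical classes, which excludes bubbling, and because embedded holomorphic spheres of square zero are automatically regular. See also \cite{wendl}.

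Let $\CS_c$ be the set of symplectic forms on $W$ that equal $\omega$ outside a compact set. Let $\CD_c$ be the group of compactly supported diffeomorphisms of $W$. Paths in $\CS_c$ and in $\CD_c$ are required to be constant outside a fixed compact set. Let $\CD$ be the group of diffeomorphisms of $\overline W$ that
\begin{itemize}
\item fix $\Sigma_0$ pointwise and induce the identity on its normal bundle,
\item preserve $\Sigma_\infty$ and are complex linear on its normal bundle.
\end{itemize}
Then $\CD_c\subset\CD$. The map $\tau$ extends to $\overline W$ as $(z,y)\mapsto(e^{2\pi}z,\phi(y))$, and it normalizes both groups.

\begin{proposition}\label{proppsi}
There is a map $\Psi\colon\CS_c\to\pi_0(\CD)$ that is constant along paths, and such that, for $g\in\CD_c$,
$$\Psi(g^*\Omega)=[g]^{-1}\Psi(\Omega)\qquad\mbox{and}\qquad\Psi(\tau_*\Omega)=\tau\,\Psi(\Omega)\,\tau^{-1}.$$
\end{proposition}
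\bp
Say that an almost complex structure $J$ on $W$ is \emph{adapted} to $\Omega$ if it is tamed by $\Omega$ and if, outside a compact set, it is the product of the structure of $\CC^*$ with a positive complex structure on $\Sigma$. The space of positive complex structures on $\Sigma$ is connected, and the space of tame structures on a symplectic vector space is contractible. Hence adapted structures exist, and any two structures adapted to the ends of a path in $\CS_c$ are joined by a path of adapted structures.

An adapted $J$ extends to $\overline W$. In the region where both $J$ and $\Omega$ are products, multiply $c\,dr\wedge d\theta$ by a positive function of $r$ so that it extends as an area form over $0$ and $\infty$. This gives a symplectic form on $\overline W$ that tames $J$. Its square and its integral over $\Sigma_0$ are positive, so its integral over $F$ is positive too. Thus Theorem~\ref{thmruled} applies.

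The surfaces $\Sigma_0$ and $\Sigma_\infty$ are $J$-holomorphic. By positivity of intersections, each sphere of the fibration meets each of them once, transversely. The sphere through $(0,y)$ therefore has a unique holomorphic parametrization $u_y\colon\CC P^1\to\overline W$ such that
$$u_y(0)=(0,y),\qquad u_y(\infty)\in\Sigma_\infty,\qquad (z\circ u_y)'(0)=1.$$
The map $\Phi_J(z,y)=u_y(z)$ is an element of $\CD$ that depends smoothly on $J$. Set $\Psi(\Omega)=[\Phi_J]$. This class does not depend on $J$, and it is constant along paths. The uniqueness of the $u_y$ gives $\Phi_{g^*J}=g^{-1}\Phi_J$ and $\Phi_{\tau_*J}=\tau\Phi_J\tau^{-1}$.
\eop

\subsection{Comparing the diffeomorphism groups}

\begin{theorem}[\cite{ee}]\label{thmee}
The group of diffeomorphisms of $\Sigma$ that are homotopic to the identity is contractible if $\Sigma$ has genus at least two. It deformation retracts onto the group of translations if $\Sigma$ is a torus.
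\end{theorem}

For $g\in\CD_c$, the composition of $g$ with the projection $W\to Z$ is a homotopy from the identity of $Z$ to itself. The track of a point under this homotopy is an element $v(g)$ of the center $\mathfrak z$ of $\pi_1(Z)$. This defines a homomorphism $v\colon\pi_0(\CD_c)\to\mathfrak z$. Its kernel does not depend on the chosen point, and it is invariant under conjugation by $\tau$.

\begin{lemma}\label{lemker}
The natural map $\ker v\to\pi_0(\CD)$ is an isomorphism.
\end{lemma}
\bp
Let $\CG$ be the group of automorphisms $(w,y)\mapsto(k(y)w,\psi(y))$ of the normal bundle $\CC\times\Sigma$ of $\Sigma_\infty$, where $k$ maps $\Sigma$ to $\CC^*$ and $\psi$ is a diffeomorphism of $\Sigma$. By isotopy extension, $\CD\to\CG$ is a fibration onto a union of components. By the uniqueness of tubular neighborhoods, the inclusion of $\CD_c$ into its fiber is a weak equivalence.

An element of $\CD$ induces a homeomorphism of $[-\infty,+\infty]\times Z$ that is the identity at $-\infty$. Its restriction at $+\infty$ is thus homotopic to the identity. So $k$ is null-homotopic and $\psi$ is homotopic to the identity. By Theorem~\ref{thmee}, the image of $\CD$ is the identity component $\CG_0$ of $\CG$.

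The null-homotopic maps from $\Sigma$ to $\CC^*$ deformation retract onto the constants of modulus one. Hence $\CG_0$ is homotopy equivalent to the rotation group $S^1$ in genus at least two, and to the translation group of $Z=T^3$ in genus one. In both cases, evaluation at a point identifies $\pi_1(\CG_0)$ with $\mathfrak z$. We get an exact sequence
$$\mathfrak z\to\pi_0(\CD_c)\to\pi_0(\CD)\to1.$$
The first map sends a loop $\gamma$ of rotations or translations to the twist $(r,p)\mapsto(r,\gamma(r)^{\pm1}p)$. Its composition with $v$ is plus or minus the identity, and the lemma follows.
\eop

\begin{lemma}\label{lemwrap}
There is a homomorphism $e\colon\pi_0(\CD_c)\to\pi_0(\operatorname{Diff}(X))$ such that $e(\tau g\tau^{-1})=e(g)$. When $g$ is supported in $I\times Z$ for an interval $I$ of length less than one, $e(g)$ is the class of the diffeomorphism of $X$ induced by $\prod_{n\in\ZZ}\tau^ng\tau^{-n}$.
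\end{lemma}
\bp
Conjugate $g$ by an increasing affine change of the variable $r$ that squeezes its support into such an $I\times Z$, and apply the given formula. The suitable affine maps form a connected set, and a single one can be used for a whole path or for finitely many elements. So $e$ is a well-defined homomorphism. It suffices to check the invariance when $g$ is already squeezed. In this case, $g$ and $\tau g\tau^{-1}$ give the same product.
\eop

\subsection{The proof}

Conjugating $f$ by an isotopy of $Y$ changes neither its isotopy class nor that of $f^*\omega$. We may therefore assume that $\BB$ is a small ball in $]0,1[\,\times\Sigma$. For $n\in\ZZ$, let $g_n\in\CD_c$ be the copy of $f$ supported in $]n,n+1[\,\times Z$. Then $e(g_n)=[f]$. Some line $\RR\times\{p\}$ avoids the support of $g_n$, so $[g_n]\in\ker v$.

Let $(\omega_s)_{s\in[0,1]}$ be a smooth path of symplectic forms from $\omega$ to $f^*\omega$. Under either hypothesis of the theorem, we can arrange that
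$$\omega_s=\omega+c_s\,dr\wedge d\theta+d\nu_s$$
for smooth families of numbers $c_s$ and of $1$-forms $\nu_s$ on $X$. For an isotopy, take $c_s=0$. When $b_1(Y)=1$, the classes $[\sigma]$ and $[dr\wedge d\theta]$ form a basis of $H^2(X;\RR)$. The coefficient of $[\sigma]$ in $[\omega_s]$ never vanishes, because $[\omega_s]^2\neq0$. It equals $1$ at both ends, and we divide $\omega_s$ by it.

Lift all these forms to $W$. For a smooth function $\chi\colon\RR\to[0,1]$, consider the closed form
\begin{align*}
\omega[\chi]&=\omega+c_{\chi(r)}\,dr\wedge d\theta+d\left(\nu_{\chi(r)}\right)\\
&=\omega_{\chi(r)}+\chi'(r)\,dr\wedge\left.\frac{\partial\nu_s}{\partial s}\right|_{s=\chi(r)}.
\end{align*}
Since $X\times[0,1]$ is compact, there is $\delta>0$ such that $\omega[\chi]$ is symplectic whenever $|\chi'|<\delta$. Fix a large integer $n$ and such a function $\chi$ that is $0$ for $r\leq0$ and $1$ for $r\geq n-2$. For $x\in[0,1]$, set $\chi_x(r)=\chi(r-x)$.

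The form $\omega[\chi_x]$ equals $\omega$ for $r\leq0$, and it equals the lift of $f^*\omega$ for $r\geq n-1$. In particular, it equals $\omega$ near the levels $r=n$ and $r=n+1$. For $k\in\{n,n+1\}$, we can thus define an element of $\CS_c$ by
$$\Omega_{x,k}=\begin{cases}\omega[\chi_x]&\mbox{for }r\leq k,\\ \omega&\mbox{for }r\geq k.\end{cases}$$
Set $\Omega=\Omega_{0,n}$. By construction, and because the lifts of the $\nu_s$ are $\tau$-invariant,
$$\Omega_{0,n+1}=g_n^*\Omega\qquad\mbox{and}\qquad\Omega_{1,n+1}=\tau_*\Omega.$$
The path $x\mapsto\Omega_{x,n+1}$ joins these two forms in $\CS_c$. Proposition~\ref{proppsi} gives
$$[g_n]^{-1}\Psi(\Omega)=\tau\,\Psi(\Omega)\,\tau^{-1}\qquad\mbox{in }\pi_0(\CD).$$
By Lemma~\ref{lemker}, $\Psi(\Omega)$ is the image of an element $[h]$ of $\ker v$, and the equality $[g_n]^{-1}[h]=[\tau h\tau^{-1}]$ holds in $\pi_0(\CD_c)$. Applying Lemma~\ref{lemwrap}, we find $[f]^{-1}e(h)=e(h)$. So $f$ is isotopic to the identity.
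\eop

\section{Proof of Theorem~\ref{thmmain}}\label{secmain}

Take the $f_m$ of Subsection~\ref{subfm}, with $Y=T^3$ in the case of the torus. They are tubular, so $f_m^*\omega$ is cohomologous to $\omega$. Choose a symplectic trivialization of $TX$ over $S^1\times\BB$. In this trivialization, $f_m^*\omega$ is the pull-back of a constant form by the matrix-valued map $df_m$. Since $db$ is null-homotopic relative to the boundary, $df_m$ is null-homotopic with compact support. This proves the first assertion.

Next, we check that the first conclusion of Theorem~\ref{thmrig} holds for every constant symplectic form $\omega$ on $T^4=S^1\times T^3$. Assume first that $\omega$ has rational coefficients. Then
$$\omega=c\,dr\wedge d\theta+\sigma,$$
where $c>0$, the map $r\colon T^3\to S^1$ is a homomorphism with connected kernel, and $\sigma$ is a constant $2$-form on $T^3$. Since $\omega$ is non-degenerate, $\sigma$ is an area form on the fibers of $r$. The flow along the kernel of $\sigma$ presents $T^3$ as the mapping torus of a translation of $T^2$, and $(T^4,\omega)$ is a fibered pair.

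For a general constant $\omega$, let $f$ be tubular and let $(\omega_s)$ be an isotopy from $\omega$ to $f^*\omega$. Choose a small constant form $\epsilon$ such that $\omega+\epsilon$ is rational. The forms
$$\omega_s+(1-s)\epsilon+sf^*\epsilon$$
are symplectic and cohomologous, and they join $\omega+\epsilon$ to $f^*(\omega+\epsilon)$. By the rational case, $f$ is isotopic to the identity.

Now assume that $f_m^*\omega$ and $f_n^*\omega$ are isotopic, or that $b_1(Y)=1$ and they are joined by a path of symplectic forms. Pulling back the path by $f_n^{-1}$ gives a path of the same kind from $(f_mf_n^{-1})^*\omega$ to $\omega$. So the tubular diffeomorphism $f_mf_n^{-1}$ is isotopic to the identity, and Theorem~\ref{thmsurg} implies that $m=n$. This proves the second and third assertions.

Finally, every class $a\in H^2(T^4;\RR)$ with $a^2\neq0$ is represented by a constant symplectic form. Therefore $\CS_a(T^4)$ has infinitely many connected components.
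\eop

\end{document}
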